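\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tilO}{\tilde{O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Computing finite type invariants in time $n^{o(k)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every finite type invariant of type $k$ can be computed from an $n$-crossing knot diagram in time $n^{O(k\sqrt{\log\log k/\log k})}$, with polylogarithmic working storage. Earlier algorithms, including the $\tilO(n^{\lceil k/2\rceil})$ algorithm of Bar-Natan, Bar-Natan, Halacheva and Scherich, have exponents linear in $k$. We also show, already for the Taylor coefficients of the Jones polynomial, that the exponent cannot be made independent of $k$ unless $\mathrm{FPT}=\#\mathrm{W}[1]$, and that an exponent $k^{1-\delta}$ would give a similar power saving for counting the solutions of 3-CNF formulas.
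\end{abstract}

\maketitle

\section{Introduction}

Any $\Q$-valued knot invariant $\zeta$ extends to knots with double points by the rule
\[\zeta(K_\times)=\zeta(K_+)-\zeta(K_-),\]
where $K_\pm$ are the two resolutions of a double point of $K_\times$. The invariant has \emph{type $k$} if this extension is zero whenever there are more than $k$ double points \cite{Vas}. A basic example is the coefficient $j_k$ in the expansion $V_K(e^h)=\sum_k j_k(K)h^k$ of the Jones polynomial \cite{BL}. An invariant of type $k$ can be computed in time polynomial in the number $n$ of crossings, and this paper is about how the degree of that polynomial grows with $k$.

The symbol $\tilO$ hides powers of $\log n$ and constants depending on the invariant. Constants hidden by $O$ are absolute unless stated otherwise. We write $\log=\log_2$ and $[N]=\{1,\dots,N\}$.

\medskip
\noindent\textbf{Main Theorem.} \textit{There is an absolute constant $c$ such that, for all $k\geq4$, every invariant of type $k$ can be computed from an $n$-crossing diagram in time}
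\[\tilO\Big(n^{\,c\,k\sqrt{\log\log k/\log k}}\Big).\]

In particular the exponent is $o(k)$. Bar-Natan, Bar-Natan, Halacheva and Scherich \cite{BBHS} lowered it from $k$ to $\lceil k/2\rceil$. Dynamic programming of the kind used for permutation patterns \cite{BKM} lowers the constant further: with Gaspers' pathwidth bound for graphs of maximum degree four \cite{Gas}, it gives $0.2458k+o(k)$. We know of no earlier sublinear exponent. Our constant $c$ is large, so the gain appears only for very large $k$, and the algorithm is not a practical one.

The speed-up comes from recent work on the Exponential Time Hypothesis. OpenAI \cite{Ope} and Claude (Anthropic) \cite{Cla} have announced subexponential algorithms for 3-SAT and its counting version; see also \cite{MP}. We know these preprints through the accounts in \cite{DL,KKN,Maj}, and we take from them the plan of Section~\ref{sec:prelim}: bring a sum to an all-to-all form, deform its wiring, recover its value from low-order data at deformations where it splits, and recurse. We claim no credit for this plan, and details of our proof may overlap with theirs.

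The contraction theorem of \cite{Ope}, as restated in \cite[Theorem A.1]{KKN}, does not itself give the Main Theorem. It evaluates a Boolean tensor network with $O(\sigma)$ wires and maximum degree at most $\lceil\sigma^{9/10}\rceil$ in time $2^{O(\sigma/\sqrt{\log\sigma})}$. For us $\sigma$ is about $k\log n$ and the degrees are about $\log n$, so its hypothesis fails when $k$ is fixed and $n$ grows. We prove a contraction theorem for that regime from scratch, using exterior algebra, and nothing below depends on those preprints. The heart of the proof is Equation~\eqref{eq:key}.

The algorithm of \cite{BBHS} stores a table of size $\tilO(n^{\lfloor k/2\rfloor})$, and becomes slower if it is given less space. Ours needs almost none.

\medskip
\noindent\textbf{Space-Aware Version of the Main Theorem.} \textit{The same running time is achieved with $\tilO(1)$ bits of storage besides the read-only input.}
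\medskip

The best one could hope for is an exponent independent of $k$. Our last result rules this out, and much more, under standard assumptions.

\medskip
\noindent\textbf{Lower Bound Theorem.} \textit{Consider the problem of computing $j_k(K)$ from $k$ and an $n$-crossing diagram of a knot $K$.}
\begin{enumerate}
\item[(a)] \textit{It is $\#\mathrm{W}[1]$-hard with parameter $k$. So it has no algorithm running in time $f(k)n^{O(1)}$ with $f$ computable, unless $\mathrm{FPT}=\#\mathrm{W}[1]$.}
\item[(b)] \textit{If it can be solved in time $2^{k^{O(1)}}n^{O(k^{1-\delta})}$ for some $\delta>0$, then for some $\delta'>0$ the solutions of a 3-CNF formula with $M$ clauses can be counted in time $2^{O(M^{1-\delta'})}$.}
\end{enumerate}
\medskip

The conclusion of (b) would refute the hypothesis called Weak \#ETH in \cite{MIT}, which the new satisfiability algorithms leave standing. Under it, and in the uniform sense of (b), the power of $k$ in the Main Theorem is optimal. We do not determine the best factor $k^{o(1)}$ that can be saved. For the \#P-hardness of the whole Jones polynomial, see \cite{JVW}.

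\section{Background}

\subsection{Gauss diagrams}
Cut a knot diagram open at a base point, and number its $2n$ passages through crossings in the order in which they are met. The \emph{Gauss diagram} has one arrow for each crossing, pointing from the upper passage to the lower one and marked with the sign of the crossing. Abstractly, a Gauss diagram with $i$ arrows is a signed, oriented perfect matching of $[2i]$. There are $k^{O(k)}$ of them with at most $k$ arrows.

For Gauss diagrams $G$ and $D$, let $\langle G,D\rangle$ be the number of sets of arrows of $D$ that become $G$ when their ends are renumbered in increasing order. As in \cite{BBHS}, the link with finite type invariants is the following result.

\begin{thm}[Goussarov--Polyak--Viro \cite{GPV}]\label{thm:GPV}
For every invariant $\zeta$ of type $k$ there are rational numbers $\omega(G)$, indexed by the Gauss diagrams with at most $k$ arrows, such that $\zeta(K)=\sum_G\omega(G)\langle G,D\rangle$ whenever $D$ is a Gauss diagram of $K$.
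\end{thm}

So it is enough to compute the numbers $\langle G,D\rangle$. The next section, which contains no knot theory, develops the tool for this.

\section{Computational Preliminaries: Counting with Exterior Algebra}\label{sec:prelim}

\subsection{Networks and array sums}
A \emph{network over $[N]$} is a finite multigraph of maximum degree at most $3$, together with a $\{0,1\}$-valued function at each vertex. This function takes one argument from $[N]$ for each incident edge. The \emph{value} of the network is the number of labelings of the edges by $[N]$ for which all vertex functions equal $1$. In this section, a call to a given function counts as one step.

\begin{thm}\label{thm:network}
Let $s\geq4$ and $N\geq2$. The value of a network over $[N]$ with at most $s$ vertices can be computed in time $(sN)^{O(s\sqrt{\log\log s/\log s})}$ with $(s\log N)^{O(1)}$ bits of storage.
\end{thm}

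The usual approach is to cut the network and try all labels on the cut edges. On an expander this costs $N^{\Omega(s)}$. We will instead rewrite the value as a linear combination of sums, each of which falls into two independent halves.

We first make the wiring uniform. Let $q=2^m$, and index rows and columns by $\{0,1\}^m$. An \emph{array sum} with entries in $[b]^\ell$ is an expression
\begin{equation}\label{eq:array}
Z=\sum_X\ \prod_uA_u(X_{u*})\prod_vB_v(X_{*v}).
\end{equation}
Here $X$ runs over the $q\times q$ arrays with entries in $[b]^\ell$, and $A_u$ and $B_v$ are $\{0,1\}$-valued functions of row $u$ and column $v$. This is a bipartite form of the clique sum of \cite{Cla}, and the next lemma is a standard two-step routing argument.

\begin{lem}\label{lem:route}
Let $b\geq 2$, $N\geq 2$ and $q^2\leq s$. The value of a network over $[N]$ with at most $s$ vertices is an array sum with entries in $[b]^\ell$, where $q^2\ell\leq26s\lceil\log_bN\rceil$. The functions $A_u,B_v$ can be evaluated in time polynomial in $s$, $\log N$ and $\log b$.
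\end{lem}

\begin{proof}
Distribute the vertices evenly among the rows. Each row then holds at most $\Delta=3\lceil s/q\rceil\leq6s/q$ ends of edges. Greedily give each edge a number in $[2\Delta]$, so that distinct edges with ends in a common row get distinct numbers. Assign each edge to a column according to its number modulo $q$.

At most $2\lceil2\Delta/q\rceil\leq26s/q^2$ ends in row $u$ belong to edges assigned to column $v$. Reserve for each of these ends a field of $\lceil\log_bN\rceil$ digits in $X_{uv}$. Let $A_u$ test that the unused digits of row $u$ equal $1$, that its fields encode elements of $[N]$, and that the functions of its vertices equal $1$ on those elements. Let $B_v$ test that the two fields of each edge assigned to column $v$ agree. The arrays passing all tests correspond bijectively to the labelings counted by the network.
\end{proof}

The main work is in the following statement. Note that the sum in it has $m^d$ terms.

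\begin{prop}\label{prop:array}
Let $m\geq4$ be a power of two, $q=2^m$ and $d=q^2\ell$. An array sum with entries in $[m]^\ell$ can be computed in time $d^{O(m^2)}\,m^{O(d\sqrt{\log m/m})}$ with $d^{O(1)}$ bits of storage.
\end{prop}

\subsection{Exterior algebra}
Let $V$ be a Euclidean space. The wedge products of subsets of an orthonormal basis of $V$ form an orthonormal basis of $\Lambda V$. A linear map $M$ of $V$ induces a map $\Lambda(M)$ of $\Lambda V$. If $V=V'\oplus V''$ is an orthogonal decomposition preserved by $M$, then for $x',y'\in\Lambda V'$ and $x'',y''\in\Lambda V''$,
\begin{equation}\label{eq:factor}
\langle x'\wedge x'',\Lambda(M)(y'\wedge y'')\rangle=\langle x',\Lambda(M)y'\rangle\,\langle x'',\Lambda(M)y''\rangle.
\end{equation}

For $w\in V$, let $\varepsilon_w$ be left multiplication by $w$ on $\Lambda V$, and let $\iota_w$ be its adjoint. If $w$ belongs to an orthonormal basis, then $\varepsilon_w\iota_w$ fixes the basis wedges containing $w$ and kills the others.

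Let $P$ be the orthogonal projection onto the span of orthonormal vectors $w_1,w_2,\dots$, and put $D=\sum_i\varepsilon_{w_i}\iota_{w_i}$. Extend the $w_i$ to an orthonormal basis. Then $D$ multiplies a basis wedge by the number of $w_i$ in it. Therefore, for $z\neq0$ and $r\geq0$,
\begin{equation}\label{eq:number}
\Lambda\big(1+(z-1)P\big)=z^D,\qquad\binom Dr=\sum_{|I|=r}\ \prod_{i\in I}\varepsilon_{w_i}\iota_{w_i}.
\end{equation}
In particular $D$ depends only on $P$. We call it the \emph{number operator} of $P$.

\subsection{Transposing one coordinate at a time}
Fix $m$ and $\ell$ as in Proposition~\ref{prop:array}. Let $V$ have the orthonormal basis
\[e_{u,v,i,a}\qquad(u,v\in\{0,1\}^m,\ i\in[\ell],\ a\in[m]).\]
A \emph{word} is a product of operators $\varepsilon_e$ and $\iota_e$, with each $e$ in this basis. Let $V_u$ be the span of the basis vectors whose first index is $u$.

Let $C\subset\{0,1\}^m$ be a subcube, let $J$ be its set of free coordinates, and let $j=|J|$. Put
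\[V_C=\bigoplus_{u\in C}V_u,\qquad d_j=2^jq\ell,\qquad\text{so that }\dim V_C=m\,d_j.\]
For $t\in J$, let $T_t$ be the involution of $V_C$ that exchanges the bits $u_t$ and $v_t$. The projections $P_t=(1-T_t)/2$ commute. Let $D_t$ be their number operators on $\Lambda V_C$, which also commute. For $j\geq 1$, set
\[r_j=\Big\lceil d_j\sqrt{2\log m/j}\Big\rceil.\]

The next lemma is a form of the level-1 inequality \cite[Chapter 5]{OD}. It is the reason for using exterior algebra: a nonzero wedge cannot use any eigenvector twice.

\begin{lem}\label{lem:window}
Let $j\geq1$, and let $(\nu_t)_{t\in J}$ be a joint eigenvalue of the $D_t$ on $\Lambda^{d_j}V_C$. Then $|\nu_t-d_j/4|\leq r_j/2$ for some $t\in J$.
\end{lem}

\begin{proof}
The space $V_C$ is a tensor product of one copy of $\R^2\otimes\R^2$ for each $t\in J$ and one further factor. The projection $P_t$ acts only on the $t$-th copy, where it has rank one. So $V_C$ has an orthonormal basis $\mathcal B$ with $P_tw=\xi_t(w)w$ for $w\in\mathcal B$. For uniformly random $w\in\mathcal B$, the numbers $\xi_t(w)\in\{0,1\}$ are independent with mean $1/4$. Wedges of this basis diagonalize all the $D_t$, so $\nu_t=\sum_{w\in S}\xi_t(w)$ for some $S\subset\mathcal B$ with $|S|=d_j=|\mathcal B|/m$.

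Choose signs $\eta_t$ with $\eta_t(\nu_t-d_j/4)\geq0$, and put $Y(w)=\sum_t\eta_t(\xi_t(w)-1/4)$. For $\beta>0$, Jensen's inequality and Hoeffding's lemma give
\[\exp\Big(\frac\beta{d_j}\sum_{t\in J}|\nu_t-d_j/4|\Big)\leq\frac1{|S|}\sum_{w\in S}e^{\beta Y(w)}\leq\frac m{|\mathcal B|}\sum_{w\in\mathcal B}e^{\beta Y(w)}\leq m\,e^{\beta^2j/8}.\]
Taking $\beta=\sqrt{8\ln m/j}$, we get $\sum_t|\nu_t-d_j/4|\leq d_j\sqrt{j\ln m/2}$. So the smallest of the $j$ terms is at most $d_j\sqrt{\ln m/(2j)}\leq r_j/2$.
\end{proof}

We now interpolate on this window, a device familiar from the polynomial method \cite{AW}. It lets us remove one coordinate from any product $\prod_tz_t^{D_t}$.

\begin{lem}\label{lem:split}
Let $j\geq1$, and let $(z_t)_{t\in J}$ be nonzero integers. On $\Lambda^{d_j}V_C$, the operator $\prod_{t\in J}z_t^{D_t}$ is an explicit rational linear combination of at most $j(d_j+1)^{j-1}m^{2r_j}$ operators
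\[W\prod_{t'\in J\setminus\{t\}}(z'_{t'})^{D_{t'}},\]
where $t\in J$, $W$ is a word of length at most $2r_j$, and $z'_{t'}\in\{z_{t'}\}\cup[d_j+1]$.
\end{lem}

\begin{proof}
At most $r_j+1$ integers $\nu\in[0,d_j]$ satisfy $|\nu-d_j/4|\leq r_j/2$. Let $p_t$ be the polynomial of least degree with $p_t(\nu)=z_t^\nu$ for all of them. Its degree is at most $r_j$. By Lemma~\ref{lem:window},
\[\prod_{t\in J}\big(z_t^{D_t}-p_t(D_t)\big)=0\quad\text{on }\Lambda^{d_j}V_C,\]
since every joint eigenvector is killed by one of the factors. Subtracting this product from $\prod_tz_t^{D_t}$ and telescoping gives
\begin{equation}\label{eq:key}
\prod_{t\in J}z_t^{D_t}=\sum_{t\in J}p_t(D_t)\prod_{t'<t}\big(z_{t'}^{D_{t'}}-p_{t'}(D_{t'})\big)\prod_{t'>t}z_{t'}^{D_{t'}}.
\end{equation}

Consider the $t$-th summand. By the Vandermonde determinant, every function on $\{0,\dots,d_j\}$ is a linear combination of the functions $\nu\mapsto z^\nu$ with $z\in[d_j+1]$. Expanding the factors with $t'<t$ in this way produces at most $(d_j+1)^{j-1}$ terms.

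Next write $p_t(D_t)$ as a linear combination of the $\binom{D_t}r$ with $r\leq r_j$. The image of $P_t$ has an orthonormal basis of $md_j/4$ vectors $w=(e-e')/\sqrt2$, where $e,e'$ are basis vectors exchanged by $T_t$. For such a vector,
\[\varepsilon_w\iota_w=\tfrac12(\varepsilon_e-\varepsilon_{e'})(\iota_e-\iota_{e'}).\]
By \eqref{eq:number}, $p_t(D_t)$ is therefore a combination of words of length at most $2r_j$. Since $r_j\leq md_j$ and $m\geq4$, the number of these words is at most
\[\sum_{r\leq r_j}4^r\binom{md_j/4}r\leq\sum_{r\leq r_j}\frac{(md_j)^r}{r!}\leq\Big(\frac{e\,md_j}{r_j}\Big)^{r_j}\leq\Big(\frac e2\,m^{3/2}\Big)^{r_j}\leq m^{2r_j}.\qedhere\]
\end{proof}

\subsection{Proofs of Proposition~\ref{prop:array} and Theorem~\ref{thm:network}}

\begin{proof}[Proof of Proposition~\ref{prop:array}]
\emph{The sum as an inner product.} Take all wedge products in lexicographic order, and write $X_{uv}(i)$ for the $i$-th digit of $X_{uv}$. Define
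\begin{align*}
x_u&=\sum_{X_{u*}}A_u(X_{u*})\bigwedge_v\bigwedge_ie_{u,v,i,X_{uv}(i)}\ \in\Lambda^{q\ell}V_u,\\
y_v&=\sum_{X_{*v}}B_v(X_{*v})\bigwedge_u\bigwedge_ie_{v,u,i,X_{uv}(i)}\ \in\Lambda^{q\ell}V_v.
\end{align*}
The map $T_1\cdots T_m$ sends $e_{v,u,i,a}$ to $e_{u,v,i,a}$. Reordering the triples $(u,v,i)$ from column order to row order takes $\ell q(q-1)/2$ transpositions, which is an even number. Also $\Lambda(T_t)=(-1)^{D_t}$ by \eqref{eq:number}. Hence
\begin{equation}\label{eq:inner}
Z=\Big\langle\bigwedge_ux_u,\ \prod_{t=1}^m(-1)^{D_t}\bigwedge_vy_v\Big\rangle.
\end{equation}

\emph{The recursion.} For a subcube $C$, put $y_C=\bigwedge_{v\in C}y_v\in\Lambda^{d_j}V_C$. We compute, more generally, the numbers
\[\Phi(C,x',z)=\Big\langle x',\ \prod_{t\in J}z_t^{D_t}\,y_C\Big\rangle.\]
Here $z_t\in\{-1\}\cup[d+1]$ and $x'=\bigwedge_{u\in C}W_ux_u$, where $W_u$ is a word in the basis vectors of $V_u$. The vector $x'$ is stored as the list of the words $W_u$.

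If $j=0$, then $C=\{u\}$ and $\Phi=\langle x_u,W_u^*y_u\rangle$. The vector $y_u$ has at most $m^{d_0}$ terms, and $W_u^*$ sends each basis wedge to zero or to a signed basis wedge. So we evaluate $\Phi$ term by term, with at most one call to $B_u$ and one call to $A_u$ for each term.

If $j\geq1$, apply Lemma~\ref{lem:split} and consider one term, with omitted coordinate $t$ and word $W$. Move $W$ to the left of the inner product. Each letter of $W^*$ acts on a single factor of $x'$, up to a sign determined by the degrees of the earlier factors. So $W^*x'$ is, up to sign, a vector of the same form as $x'$.

Let $C_0$ and $C_1$ be the halves of $C$ on which $u_t=0$ and $u_t=1$. Reordering the homogeneous factors, write $W^*x'=\pm x'_0\wedge x'_1$ and $y_C=\pm y_{C_0}\wedge y_{C_1}$, with $x'_0\in\Lambda V_{C_0}$ and $x'_1\in\Lambda V_{C_1}$. By \eqref{eq:number}, the remaining operator is $\Lambda(M)$ for
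\[M=\prod_{t'\neq t}\big(1+(z'_{t'}-1)P_{t'}\big).\]
This map does not change the bit $u_t$, so it preserves $V_{C_0}$ and $V_{C_1}$. By \eqref{eq:factor}, the term equals
\[\pm\,\Phi(C_0,x'_0,z')\,\Phi(C_1,x'_1,z'),\]
with a known sign. We compute the two factors recursively, one after the other.

\emph{Storage.} The coefficients in Lemma~\ref{lem:split} are obtained from $O(m)$ linear systems of size at most $d+1$, whose entries have $d^{O(1)}$ bits. So within one call they have a common denominator, and numerators, of $d^{O(1)}$ bits.

Each value of $\Phi$ has the form $\langle x',\Lambda(M)y_C\rangle$. Here $x'$ and $y_C$ have coefficients in $\{0,\pm1\}$, while $M$ has size at most $md$ and entries in $2^{-m}\Z$ of absolute value at most $(d+1)^m$. So the value lies in $2^{-md}\Z$ and has $d^{O(1)}$ bits. Each of the $m+1$ levels of the recursion stores only its arguments, the index of the current term, and a partial sum. This takes $d^{O(1)}$ bits in all.

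\emph{Time.} Each term costs $d^{O(1)}$ steps apart from its recursive calls. So the total time is at most
\[d^{O(1)}\,m^{d_0}\prod_{j=1}^m2j\,(d+1)^{j-1}m^{2r_j}=d^{O(m^2)}\,m^{d_0+2\sum_jr_j}.\]
We have $d_j=2^{j-m}d$, and $m/j\leq m-j+1$ for $1\leq j\leq m$. Thus
\[\sum_{j=1}^mr_j\leq m+d\sqrt{\frac{2\log m}m}\,\sum_{i\geq0}2^{-i}\sqrt{i+1}\leq m+4d\sqrt{\frac{2\log m}m}.\]
Since also $d_0=d/2^m\leq d/\sqrt m$, the stated bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:network}]
If $s<256$, try all labelings. Otherwise let $m\geq4$ be the largest power of two with $4^m\leq s$, so that $\frac14\log s\leq m\leq\frac12\log s$. Lemma~\ref{lem:route} with $b=m$ gives an array sum with $d\leq26s\lceil\log_mN\rceil$, and hence $m^d\leq(mN)^{26s}$. Proposition~\ref{prop:array} evaluates it in time
\[(sN)^{O(\log^2s)}\,(mN)^{O(s\sqrt{\log m/m})}=(sN)^{O(s\sqrt{\log\log s/\log s})},\]
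with $(s\log N)^{O(1)}$ bits of storage.
\end{proof}

\section{Main Result}\label{sec:main}

It remains to express each number $\langle G,D\rangle$ as the value of a network whose size does not depend on $n$.

\medskip
\noindent\textbf{Main Theorem.} \textit{There is an absolute constant $c$ such that, for all $k\geq4$, every invariant of type $k$ can be computed from an $n$-crossing diagram in time $\tilO(n^{ck\sqrt{\log\log k/\log k}})$.}

\begin{proof}
Let $D$ be the Gauss diagram of the input, with $n\geq1$ arrows. Let $G$ be a Gauss diagram with $i\leq k$ arrows. We build a network over $[2n]$ whose vertices are the $2i$ ends of $G$. It has one edge for each arrow of $G$, and one edge joining each end to the next.

The function at an end $a$ makes the following tests. The label on the arrow edge at $a$ must be the tail of an arrow $\alpha$ of $D$ with the same sign as that arrow of $G$. Let $p$ be the tail of $\alpha$ if $a$ is a tail, and the head of $\alpha$ if $a$ is a head. The label on the edge to $a-1$, if there is one, must be less than $p$. The label on the edge to $a+1$, if there is one, must equal $p$.

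A labeling that passes all tests is the same thing as an increasing map from the ends of $G$ to the ends of $D$ that preserves arrows, orientations and signs. So the value of the network is $\langle G,D\rangle$. Each vertex function can be evaluated in time $\tilO(n)$ and space $O(\log n)$.

Apply Theorem~\ref{thm:network} with $s=2k$ and $N=2n$ to each $G$ in turn. This produces all the numbers $\langle G,D\rangle$ in total time
\[k^{O(k)}\,n^{O(k\sqrt{\log\log k/\log k})},\]
and Theorem~\ref{thm:GPV} completes the proof.
\end{proof}

The sum in Theorem~\ref{thm:GPV} can be accumulated one term at a time. Apart from the fixed table $\omega$, the algorithm then stores $(k\log n)^{O(1)}$ bits.

\medskip
\noindent\textbf{Main Theorem} (space-aware version). \textit{The same running time is achieved with $\tilO(1)$ bits of storage besides the read-only input.}\hfill$\square$
\medskip

The count of subdiagrams did not use that $D$ comes from a planar diagram. So the same bounds hold for counting permutation patterns of length $k$, which is the case where all tails precede all heads.

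\section{Lower Bounds}\label{sec:lower}

We now go in the other direction, and use $j_k$ to solve counting problems on graphs.

\subsection{The weight system of the Jones polynomial}
On a knot with exactly $k$ double points, $j_k$ depends only on the chord diagram $\Gamma$ of the double points. Call this value $w(\Gamma)$. We recall its standard description \cite{BN}. The skein relation for the Jones polynomial can be written as
\[V_{L_+}-V_{L_-}=(1-e^{-h})V_{L_+}+(e^h-1)V_{L_-}+(e^{h/2}-e^{-h/2})V_{L_0},\]
and each of the three coefficients is $h+O(h^2)$. At $h=0$, a link with $\kappa$ components has $V=(-2)^{\kappa-1}$. Applying the relation at every double point gives
\[w(\Gamma)=\sum_S2^{k-|S|}(-2)^{\kappa(S)-1}=\frac12\sum_S2^{k-|S|}(-1)^{|S|}2^{\kappa(S)}.\]
Here $S$ runs over the sets of chords, and $\kappa(S)\equiv|S|+1\pmod2$ is the number of components after smoothing $S$.

Place the tensor $\sum_{a,b}E_{ab}\otimes E_{ba}$ of $2\times2$ matrix units on each chord in $S$, with one factor at each end. Multiplying along the knot and taking the trace gives $2^{\kappa(S)}$. So $w(\Gamma)$ is half the trace obtained when every chord carries
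\begin{equation}\label{eq:pauli}
2(1\otimes1)-\sum_{a,b}E_{ab}\otimes E_{ba}=\frac32(1\otimes1)-\frac12\sum_{c=1}^3\sigma_c\otimes\sigma_c,
\end{equation}
where $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices.

Suppose now that a chord diagram $\Gamma$ has $M$ chords, colored with $k$ colors. A \emph{selection} is a subdiagram with exactly one chord of each color. Let $w_{\mathrm{col}}(\Gamma)$ be the sum of $w$ over all selections.

\begin{lem}\label{lem:colors}
The number $w_{\mathrm{col}}(\Gamma)$ is a signed sum of $2^k$ values of $j_k$, on knot diagrams that have $O(M^2)$ crossings and can each be constructed in polynomial time.
\end{lem}

\begin{proof}
Draw the knot as a line. For each chord, push a thin finger from one end along a semicircle until it crosses the line at the other end. Make one of the two intersections there a double point, and resolve all other intersections arbitrarily. This realizes $\Gamma$ with $O(M^2)$ crossings.

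For a set $U$ of colors, let $K_U$ be the knot in which the double points with colors in $U$ are resolved positively and the others negatively. For a set $S$ of chords, let $K^S$ keep the double points in $S$ and resolve the others negatively. Since $j_k(K_+)=j_k(K_-)+j_k(K_\times)$, the number $j_k(K_U)$ is the sum of $j_k(K^S)$ over all $S$ whose colors lie in $U$.

Hence $\sum_U(-1)^{k-|U|}j_k(K_U)$ is the sum of $j_k(K^S)$ over the sets $S$ that use every color. The terms with $|S|>k$ vanish, and the remaining terms add up to $w_{\mathrm{col}}(\Gamma)$.
\end{proof}

\subsection{From graphs to knots}
Let $H$ be a simple graph without isolated vertices, and for each edge $e=uv$ let $R_e\subset[N]^2$ be a relation. A \emph{solution} is a map $a\colon V(H)\to[N]$ with $(a_u,a_v)\in R_e$ for every edge $e=uv$.

\begin{prop}\label{prop:reduce}
Let $k=|V(H)|+2|E(H)|$. The number of solutions can be computed from at most $2^{3k}$ values of $j_k$, on diagrams with $O(k^2N^4)$ crossings, in additional time $2^{O(k)}N^{O(1)}$.
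\end{prop}

\begin{proof}
\emph{The diagrams.} Let $e_1,\dots,e_p$ be the edges of $H$, and let $f_1,\dots,f_{2p}$ be the palindromic list $e_1,\dots,e_p,e_p,\dots,e_1$. The $k$ colors are the vertices of $H$ and the indices $i\in[2p]$. The \emph{colors at $v$} are $v$ itself and the indices $i_1<\dots<i_g$ for which $f_i$ contains $v$. In noncommuting variables indexed by the colors, put
\[L_v=[x_{i_1},[x_{i_2},\dots[x_{i_g},x_v]\dots]].\]
This is a signed sum of $2^g$ monomials. Each monomial is an ordering $\pi_v$ of the colors at $v$.

Choose for every $v$ one such ordering $\pi_v$ and a side $\theta_v\in\{\text{left},\text{right}\}$. There are $2^{4p+|V(H)|}\leq2^{2k}$ choices $(\pi,\theta)$. For each of them we define a colored chord diagram $\Gamma_{\pi,\theta}$. Divide the line into intervals $I_v$, one for each vertex. The interval $I_v$ consists of consecutive blocks $I_{v,1},\dots,I_{v,N}$, with an extra zone on the side $\theta_v$. Each block has one slot for each color at $v$, in the order $\pi_v$. There are two kinds of chords.
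\begin{itemize}
\item For each $i$, with $f_i=uv$, and each $(a,a')\in R_{f_i}$, a chord of color $i$ joins slot $i$ of $I_{u,a}$ to slot $i$ of $I_{v,a'}$.
\item For each $v$ and each $a\in[N]$, a chord of color $v$ joins slot $v$ of $I_{v,a}$ to the extra zone of $I_v$.
\end{itemize}
Within a slot or an extra zone all ends have the same color, and their order is irrelevant. There are at most $kN^2$ chords. We claim that
\begin{equation}\label{eq:count}
\sum_{\pi,\theta}\operatorname{sign}(\pi)\,w_{\mathrm{col}}(\Gamma_{\pi,\theta})=\mu(H)\cdot\#\{\text{solutions}\},
\end{equation}
where $\operatorname{sign}(\pi)$ is the product of the signs of the chosen monomials, and $\mu(H)\neq0$ is computable in time $2^{O(k)}$. By Lemma~\ref{lem:colors}, this will prove the proposition.

\emph{Only solutions contribute.} The set of chords does not depend on $(\pi,\theta)$, so we may fix a selection and sum its weight over $(\pi,\theta)$. Expand \eqref{eq:pauli}, so that the chord of each color $\gamma$ carries one matrix $M_\gamma\in\{1,\sigma_1,\sigma_2,\sigma_3\}$ at both ends.

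Fix $v$. For each color $\gamma$ at $v$, let $a(\gamma)$ be the block of $I_v$ containing an end of the selected chord of that color. The product of the matrices along the blocks of $I_v$ is ordered by $a(\gamma)$, with ties broken by $\pi_v$. Its signed sum over $\pi_v$ can therefore be found as follows. Evaluate $L_v$ in the $N$-th tensor power of the matrix algebra, with $M_\gamma$ placed in factor $a(\gamma)$, and then multiply the $N$ factors in order.

Elements placed in different factors commute. Working outwards from the innermost bracket, we see that the result is zero unless all the $a(\gamma)$ equal $a(v)$. In that case it is $L_v(M)$. The selections that survive at every vertex correspond bijectively to the solutions, and each of them contributes the same number $\mu(H)$.

\emph{The constant is not zero.} Summing over $\theta_v$ as well, the interval $I_v$ contributes $L_v(M)M_v+M_vL_v(M)$. Every color occurs in some $L_v$, and $L_v(M)=0$ if one of its arguments is the identity. So only Pauli matrices contribute, with the overall coefficient $(-1/2)^k$.

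Let $\mathfrak g$ be the space of traceless complex $2\times 2$ matrices. Since $\sigma_c\sigma_{c'}+\sigma_{c'}\sigma_c=2\delta_{cc'}$, every linear map $F$ of $\mathfrak g$ satisfies
\[\sum_c\big(F(\sigma_c)\sigma_c+\sigma_cF(\sigma_c)\big)=2\tr_{\mathfrak g}(F)\cdot1.\]
So after summing over $M_v$, the interval $I_v$ contributes the scalar $2\tr_{\mathfrak g}(\ad M_{i_1}\cdots\ad M_{i_g})$. For an edge $e=uv$, let $\Omega_e$ be the operator $\sum_c\ad\sigma_c\otimes\ad\sigma_c$, acting on the factors $u$ and $v$ of $\mathfrak g^{\otimes V(H)}$. Summing over the remaining matrices gives
\[\mu(H)=(-1/2)^k\,2^{|V(H)|}\,\tr\big(\Omega_{e_1}\cdots\Omega_{e_p}\Omega_{e_p}\cdots\Omega_{e_1}\big).\]
Each $\Omega_e$ is Hermitian. It is also invertible, since its eigenvalues are $-8$, $-4$ and $4$, on the summands of dimensions $1$, $3$ and $5$ of $\mathfrak g\otimes\mathfrak g$. So the trace equals $\tr(GG^*)>0$, where $G=\Omega_{e_1}\cdots\Omega_{e_p}$. The formula also shows that $\mu(H)$ is computable in time $2^{O(k)}$. This proves \eqref{eq:count}.
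\end{proof}

\subsection{Proof of the Lower Bound Theorem}

\begin{proof}[Proof of (a)]
Let $H$ be the complete graph on $\kappa\geq2$ vertices, and let every $R_e$ be the adjacency relation of a given $N$-vertex graph. The number of solutions is $\kappa!$ times the number of $\kappa$-cliques of that graph. Proposition~\ref{prop:reduce}, with $k=\kappa^2$, is then a parameterized Turing reduction from counting cliques, which is $\#\mathrm W[1]$-complete \cite{FG}.
\end{proof}

\begin{proof}[Proof of (b)]
We route the formula through a small sparse graph, in the manner of Marx \cite{Marx}. Suppose that $j_k$ can be computed in time $2^{O(k^\alpha)}n^{O(k^{1-\delta})}$, where we may assume $\alpha\geq1$ and $0<\delta<1$. In this proof, constants may depend on the assumed algorithm.

Take a 3-CNF formula with $M$ clauses, where $M$ is large and every variable occurs. Its number of solutions is the value of a network over $[2]$ with at most $4M$ vertices. This network has one vertex for each clause. For each variable it has a path of vertices testing equality, one for each occurrence, each joined to the corresponding clause. Let $q=2^m$ be the largest power of two with $q\leq M^{1/(2\alpha)}$. Lemma~\ref{lem:route} turns the network into an array sum with entries in $[2]^\ell$, where $\ell=O(M/q^2)$.

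Let $H$ be the $m$-dimensional cube graph. Route the entry $X_{uv}$ along the walk from $u$ to $v$ whose $t$-th vertex, for $0\leq t\leq m$, takes its first $t$ coordinates from $v$ and the others from $u$. For each $t$, every vertex is the $t$-th vertex of exactly $q$ walks. A label of a vertex $u$ will be an assignment of values to all entries routed through $u$. These entries include all of row $u$ and all of column $u$, and the number of labels is at most
\[N=2^{(m+1)q\ell}=2^{O(Mm/q)}.\]
The relation on an edge of $H$ requires the two labels to agree on their common entries, and requires each label to pass the row and column tests of its own vertex. The solutions then correspond bijectively to the arrays counted by \eqref{eq:array}.

Apply Proposition~\ref{prop:reduce}, with $k=(m+1)q$. The logarithm of the total running time is
\[O\big(k^\alpha+k^{1-\delta}(\log k+Mm/q)\big)=O\big(M^{1/2}\log^\alpha M+M^{1-\delta/(2\alpha)}\log^2M\big).\]
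This is $O(M^{1-\delta'})$ for $\delta'=\delta/(3\alpha)$.
\end{proof}

\begin{thebibliography}{BBHS}

\bibitem[AW]{AW} J.~Alman and R.~Williams, \emph{Probabilistic rank and matrix rigidity}, Proc. STOC 2017.

\bibitem[BBHS]{BBHS} D.~Bar-Natan, I.~Bar-Natan, I.~Halacheva and N.~Scherich, \emph{Computing finite type invariants efficiently}, arXiv:2408.15942.

\bibitem[BKM]{BKM} B.~A.~Berendsohn, L.~Kozma and D.~Marx, \emph{Finding and counting permutations via CSPs}, Algorithmica \textbf{83} (2021).

\bibitem[BL]{BL} J.~S.~Birman and X.-S.~Lin, \emph{Knot polynomials and Vassiliev's invariants}, Invent. Math. \textbf{111} (1993), 225--270.

\bibitem[BN]{BN} D.~Bar-Natan, \emph{On the Vassiliev knot invariants}, Topology \textbf{34} (1995), 423--472.

\bibitem[Cla]{Cla} Claude (Anthropic), \emph{A $2^{o(n)}$ time algorithm for 3-SAT}, preprint, October 2026.

\bibitem[DL]{DL} F.~Dias and Y.~Lima, \emph{Limits and constants of OpenAI's claimed ETH refutation}, arXiv:2611.00517.

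\bibitem[FG]{FG} J.~Flum and M.~Grohe, \emph{The parameterized complexity of counting problems}, SIAM J. Comput. \textbf{33} (2004), 892--922.

\bibitem[Gas]{Gas} S.~Gaspers, \emph{Path decompositions of sparse graphs via Gaussian sweeps and faster exponential algorithms}, arXiv:2611.05146.

\bibitem[GPV]{GPV} M.~Goussarov, M.~Polyak and O.~Viro, \emph{Finite-type invariants of classical and virtual knots}, Topology \textbf{39} (2000), 1045--1068.

\bibitem[JVW]{JVW} F.~Jaeger, D.~L.~Vertigan and D.~J.~A.~Welsh, \emph{On the computational complexity of the Jones and Tutte polynomials}, Math. Proc. Cambridge Philos. Soc. \textbf{108} (1990), 35--53.

\bibitem[KKN]{KKN} T.~Koana, S.~Kumabe and J.~Nederlof, \emph{Subexponential-time algorithms for $k$-Set Cover and Hamiltonicity via containers}, arXiv:2612.05927.

\bibitem[Maj]{Maj} R.~Majdoddin, \emph{Lowered crossover points of Anthropic's subexponential 3-SAT algorithm}, arXiv:2610.41622.

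\bibitem[Mar]{Marx} D.~Marx, \emph{Can you beat treewidth?}, Theory Comput. \textbf{6} (2010), 85--112.

\bibitem[MIT]{MIT} MIT Hardness Group, J.~Brunner, E.~D.~Demaine, F.~Frei, T.~Gomez, M.~Hecher, J.~Li and J.~Lynch, \emph{ETH is dead, long live SH}, arXiv:2611.02650.

\bibitem[MP]{MP} N.~Mazor and R.~Pass, \emph{Counting from geographic information retrieval: an elementary refutation of ETH}, ECCC TR26-347, 2026.

\bibitem[OD]{OD} R.~O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.

\bibitem[Ope]{Ope} OpenAI, \emph{The Exponential Time Hypothesis is false}, preprint, October 2026.

\bibitem[Vas]{Vas} V.~A.~Vassiliev, \emph{Cohomology of knot spaces}, in Theory of Singularities and Its Applications, Adv. Soviet Math. \textbf{1}, Amer. Math. Soc., 1990, 23--69.

\end{thebibliography}

\end{document}
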